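\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\sub}{f_{\mathrm{sub}}}
\newcommand{\tens}{\boxtimes}
\newcommand{\vac}{\mathbf{1}}
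\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rep}{Rep}
\DeclareMathOperator{\len}{length}

\title[Big module categories for weight-lisse algebras]{Rigid tensor structure on big module categories\\ for weight-lisse vertex operator (super)algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Call a strongly finitely generated vertex operator algebra weight-lisse if the charge-zero part of its $C_2$-algebra is finite over the polynomials in its Heisenberg fields. We prove that the finitely-generated weight modules for a simple self-contragredient weight-lisse algebra have finite length and form a rigid braided tensor category. This applies to the subregular $W$-algebra of $\mathfrak{sl}_n$ at every admissible level with denominator at least $n-1$. Apart from the rational cases, the result was previously known for $n=2$ and for the two levels treated by Creutzig, McRae and Yang. It also applies to the dual principal $W$-superalgebras of $\mathfrak{sl}_{n|1}$, to subregular $W$-algebras of type $B$, and to affine $\mathfrak{sl}_3$ and $\mathfrak{sp}_{2n}$ at admissible levels with denominator $2$. For the subregular algebras of type $A$ we also show that there are enough projectives. The weight-lisse hypothesis cannot be dropped: weight modules for affine $\mathfrak{sl}_3$ at an admissible level admit vertex algebraic tensor structure if and only if the denominator is at most $2$.
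\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Modules for a simple self-contragredient vertex operator algebra (VOA) are expected to form a rigid braided tensor category as soon as the algebra is finite enough. For $C_2$-cofinite, or lisse, algebras this is now a theorem, due to Huang in the rational case \cite{Hu1} and to McRae in general \cite{McR}. Affine VOAs and $W$-algebras at admissible levels are usually not lisse. Their natural representations are weight modules, whose conformal weight spaces may be infinite dimensional and whose conformal weights may be unbounded below. The general theorems on $C_1$-cofinite modules \cite{Hu2,McR} do not cover such modules, and tensor structure on them has so far been obtained one family at a time, from detailed knowledge of the representations.

\subsection{General results}

Creutzig, McRae and Yang proved in \cite[Theorem 3.14]{CMY} that the finitely-generated weight modules form a rigid braided tensor category when the algebra is a simple current extension of a singlet algebra tensored with a Heisenberg algebra. Here we replace the singlet algebra by a condition on the $C_2$-algebra $R_V=V/C_2(V)$.

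Let $V$ be a strongly finitely generated vertex operator (super)algebra of CFT type, and let $\fh$ be a space of weight-one fields whose zero modes commute and act semisimply. We call $V$ \emph{weight-lisse} if the charge-zero subalgebra $R_V^0$ is a finite module over the symmetric algebra $S(\fh)$. Geometrically, the Hamiltonian reduction of the associated variety by the torus of $\fh$ is a point. For $\fh=0$ this is $C_2$-cofiniteness.

Our main result is Theorem \ref{thm:main}. Suppose that $V$ is simple, self-contragredient and weight-lisse, and that its charge-zero subalgebra is a $\ZZ$-graded VOA. (The last condition is automatic when $V$ is a $\ZZ$-graded VOA.) Then:
\begin{itemize}
\item Every finitely-generated weight $V$-module has finite length.
\item These modules admit the braided tensor (super)category structure of \cite{HLZ}.
\item This tensor category is rigid, with duals given by contragredients, and it is ribbon when $V$ is $\ZZ$-graded.
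\end{itemize}
The same holds if $\fh$ is allowed to act non-semisimply on modules.

The proof uses no classification of modules. Following Creutzig's treatment of affine $\fsl_2$ \cite{Cr}, which is based on the Kazama--Suzuki construction \cite{KS}, we twist $V$ by a positive definite lattice to get an algebra $U$. There are two new steps. First, the whole of $R_U$ is finite over the Heisenberg fields of $U$ (Proposition \ref{prop:twist}). Second, for any simple VOA with this property, the length of a module $N$ is at most a constant times $\dim N/C_1(N)$ (Theorem \ref{thm:length}). We prove this by comparing the growth of characters, using a version of Nahm's argument \cite{Na,GK,Mi}. The length bound supplies the hypotheses of McRae's rigidity theorem \cite{McR}, which builds on work of Etingof and Penneys \cite{EP}. We then return from $U$ to $V$ by the extension theory of \cite{CKM,CMY3}, as in \cite{CMY,Cr}.

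\subsection{\texorpdfstring{$W$}{W}-(super)algebras at admissible levels}

Consider the simple subregular $W$-algebra of $\fsl_n$ at level $k=-n+u/v$, with $u,v\geq n$ coprime. The cases $(u,v)=(n,n+1)$ and $(n+1,n)$ are the subject of \cite{CMY}, and the $\beta\gamma$ algebra was treated earlier in \cite{AW}. For $n=2$ and all $(u,v)$, the abelian category was determined in \cite{ACK}, tensor structure in \cite{Cr}, and rigidity in \cite{CMY2,NORW}; the category has now been described in quantum group terms \cite{CL}. As far as we know, both tensor structure and rigidity were open in all remaining cases, including the other Bershadsky--Polyakov algebras.

Theorem \ref{thm:examples} settles all $n$, $u$ and $v$. It also covers the dual $W$-superalgebras, the subregular $W$-algebras of type $B$, and affine $\fsl_3$ and $\mathfrak{sp}_{2n}$ at admissible levels with denominator $2$ (see \cite{CRR,FRR} for earlier work on $\fsl_3$). For subregular algebras of type $A$, Theorem \ref{thm:proj} shows that there are enough projectives. Proposition \ref{prop:C1} proves \cite[Conjecture 1.1]{CMY}, on contragredients of $C_1$-cofinite modules, for the subregular algebras of both types.

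\subsection{Beyond weight-lisse algebras}

One would like the main theorem to hold for every affine VOA and $W$-algebra at admissible level, with $\fh$ maximal. This is false. Theorem \ref{thm:sl3} shows that weight modules for $L_k(\fsl_3)$ at admissible level have vertex algebraic tensor structure exactly when $L_k(\fsl_3)$ is weight-lisse. The obstruction comes from modules with infinite multiplicities in the realization of Adamovi\'c, Creutzig and Genra \cite{ACG}.

We do not prove such a converse for arbitrary $V$, nor \cite[Conjecture 1.1]{CMY} for all quasi-lisse algebras. Unlike \cite{CMY}, we do not compute fusion rules or Loewy diagrams, and we do not treat twisted modules. Some extensions allowed there, such as a lattice algebra tensored with a singlet algebra, are not weight-lisse.

\section{Preliminaries}

\subsection{Vertex operator superalgebras and weight modules}\label{sec:weight}

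Except in Section \ref{sec:sl3}, all vertex operator superalgebras are of CFT type: $V=\bigoplus_{n\in\frac12\ZZ_{\geq0}}V_{(n)}$ with $V_{(0)}=\CC\vac$ and $\dim V_{(n)}<\infty$. Parity and conformal weight need not be correlated. We write $Y(v,z)=\sum_n v_nz^{-n-1}$, and $L(n)$ for the Virasoro modes. ``Homogeneous'' refers to all gradings present. Recall that $V$ is strongly finitely generated if and only if $R_V$ is a finitely generated algebra, and that a simple $V$ is self-contragredient if and only if $L(1)V_{(1)}=0$ \cite{Li1}.

A \emph{toral subspace} is an even subspace $\fh\subseteq V_{(1)}$ such that $h_0h'=0$ and $h_0$ is semisimple on $V$ for all $h,h'\in\fh$. We write $\fh[t]$ for the span of the modes $h_n$ with $n\geq0$. The eigenvalues of the zero modes are called \emph{charges}. Thus $V=\bigoplus_{\alpha\in Q}V^\alpha$, where $Q\subseteq\fh^*$ is the group generated by the charges of $V$. If $V$ is strongly finitely generated, then $Q$ is free of finite rank.

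\begin{defi}
$V$ is \emph{weight-lisse} for $\fh$ if $R_V$ is finitely generated and $R_V^0$ is a finite $S(\fh)$-module. It is \emph{lisse over $\fh$} if $R_V$ itself is a finite $S(\fh)$-module.
\end{defi}

When $R_V$ is finitely generated, so is $R_V^0$. In that case $V$ is weight-lisse exactly when every homogeneous element of $R_V^0$ of positive weight is nilpotent modulo $\fh$.

A \emph{generalized module} is a direct sum of generalized $L(0)$-eigenspaces $M_{[\Delta]}$. It is \emph{grading restricted} if, for each $\Delta$, we have $\dim M_{[\Delta]}<\infty$ and $M_{[\Delta-n]}=0$ for $n\gg0$.

\begin{defi}
A \emph{weight module} is a generalized module $M=\bigoplus_{\mu\in\fh^*}M^\mu$, where the $M^\mu$ are the generalized eigenspaces for the zero modes of $\fh$, such that each $M^\mu$ is grading restricted. Let $\cW_V$ be the category of finitely-generated weight modules, and let $\cO_V$ be its full subcategory on which these zero modes are semisimple.
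\end{defi}

The category $\cO_V$ is called $\cO_V^{\mathrm{loc}}$ in \cite{CMY}. Contragredients $M'$ of weight modules are taken with respect to both gradings. Note that $\fh[t]$ acts locally finitely on weight modules and on grading-restricted modules.

A \emph{negative mode} is an operator $v_n$ with $n<0$ and $v$ homogeneous of positive weight. The images of the negative modes on a module $N$ span $C_1(N)$, and we set $d(N)=\dim N/C_1(N)$. The category of grading-restricted generalized modules with $d(N)<\infty$ is denoted $\cC^1_V$.

The submodule generated by a vector $w$ is spanned by the vectors $v_nw$ \cite[Proposition 4.5.6]{LL}. If $V$ is simple, then $Y(u,z)v\neq0$ for all non-zero $u,v\in V$ \cite[Proposition 11.9]{DL}. Now suppose that a simple $V$ is graded by an abelian group, with the conformal vector in degree $0$. These two facts show that the degrees that occur form a subgroup and that each non-zero $V^\alpha$ is a simple $V^0$-module. They also show that $V^\alpha\cdot V^{-\alpha}=V^0$, where the dot denotes the span of all $u_nv$.

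\subsection{Filtrations}\label{sec:filt}

We use Li's standard filtration \cite{Li3}. Let $N$ be a module generated by a parity-graded subspace $E$ with a finite basis $\{e_i\}$, and assign each $e_i$ a real degree $p_i$. Let $G_pN$ be the span of the vectors $v^1_{n_1}\cdots v^k_{n_k}e_i$ with $v^j$ homogeneous and $p_i+\sum_j\wt v^j\leq p$. A mode $v_n$ induces an operator $\bar v_n$ of degree $\wt v$ on $\gr N$. Put $\bar v(z)=\sum_n\bar v_nz^{-n-1}$.

The commutator formula shows that the operators $\bar v_n$ supercommute. Hence any polynomial in them that kills $E$ is zero on $\gr N$. The normally ordered product formula shows that
\begin{equation}\label{eq:hom}
\overline{u_{-1}v}(z)=\bar u(z)\bar v(z),\qquad\overline{u_{-2}v}(z)=0.
\end{equation}
So $v\mapsto\bar v(z)$ defines an algebra homomorphism on $R_V$. In particular, if homogeneous vectors $a^i$ generate $R_V$, then $\gr N$ is generated from $E$ by the operators $\bar a^i_n$.

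\subsection{Tensor categories}

We need the following three results. In the first two, $U$ is a $\ZZ$-graded VOA such that $\cC=\cC^1_U$ is closed under submodules and contragredients.

\begin{thm}[{\cite[Theorem 2.25]{CMOY}; see also \cite{Hu2}}]\label{thm:HLZ}
The category $\cC$ admits the vertex algebraic braided tensor category structure of \cite{HLZ}, with twist $e^{2\pi iL(0)}$.
\end{thm}

Let $\Ind(\cC)$ consist of the generalized $U$-modules that are unions of their submodules in $\cC$.

\begin{thm}[{\cite[Theorems 7.1 and 7.7]{CMY3}, \cite[Proposition 2.65 and Theorem 3.65]{CKM}}]\label{thm:ext}
Let $A$ be a vertex operator superalgebra in $\Ind(\cC)$ that contains $U$ in its even part, with the same conformal vector. The generalized $A$-modules in $\Ind(\cC)$ form a vertex algebraic braided tensor (super)category $\rep^0A$. It is a full tensor subcategory of the category $\rep A$ of possibly non-local $A$-modules. Induction $\cF(N)=A\tens N$ is a monoidal functor to $\rep A$, and $\cF(N)$ lies in $\rep^0A$ if and only if the monodromy of $A$ with $N$ is trivial.
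\end{thm}

When $A$ has a non-zero odd part, the objects $N$ here carry a parity grading, as in \cite{CKM}.

\begin{thm}[{\cite[Theorem 1.1]{McR}}]\label{thm:McR}
Let $\cC$ be a $\CC$-linear abelian braided monoidal category with a twist and a simple unit $\vac$. Suppose there is an anti-equivalence $D$ with natural isomorphisms $\Hom(X\tens Y,\vac)\cong\Hom(X,DY)$. If $\dim\End(X^{\tens n})<n!$ for some $n$, then $X$ is rigid.
\end{thm}

The statement in \cite{McR} assumes a pivotal structure, which is equivalent to a twist by \cite[Proposition 7.1]{BD}.

Finally, suppose $\xi$ lies in a toral subspace of $U$ and $\xi_0$ has integer eigenvalues on $U$. The \emph{spectral flow} $\sigma^\xi N$ of a module $N$ has vertex operator $Y_N(\Delta(\xi,z)\,\cdot\,,z)$, where
\[
\Delta(\xi,z)=z^{\xi_0}\exp\Big(-\sum_{n\geq1}\frac{\xi_n}{n}(-z)^{-n}\Big)
\]
\cite{Li2}. It replaces $L(-1)$ by $L(-1)+\xi_{-1}$, and $L(0)$ by $L(0)+\xi_0$ plus a constant. The map $\cY\mapsto\cY(\Delta(\xi,z)\,\cdot\,,z)$ is a natural bijection from intertwining operators of type $\binom{N_3}{N_1\,N_2}$ to those of type $\binom{\sigma^\xi N_3}{N_1\;\sigma^\xi N_2}$. This is \cite[Proposition 2.4]{Li2}, whose proof applies unchanged to logarithmic operators.

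\section{Algebras that are lisse over a toral subspace}\label{sec:lisse}

In this section $U$ is lisse over a toral subspace $\fa$. Fix homogeneous $a^1,\dots,a^s\in U$ of positive weight that generate $R_U$ and include a basis of $\fa$.

\subsection{\texorpdfstring{$C_1$}{C1}-cofiniteness}

In the first lemma $U$ may be a $\frac12\ZZ$-graded superalgebra.

\begin{lem}\label{lem:cof}
For each $m\geq0$ there is a constant $c(m)$ with the following property. Let $N$ be a generalized $U$-module generated by a finite-dimensional $\fa[t]$-stable subspace $E$, and suppose $a^i_nE=0$ for all $i$ and all $n\geq m$. Then $N$ lies in $\cC^1_U$, and $d(N)\leq c(m)\dim E$.
\end{lem}

\begin{proof}
Filter $N$ with $E$ in degree $0$. Then $\bar a^i_n=0$ for $n\geq m$. Also $\bar h_n=0$ for $h\in\fa$ and $n\geq0$, because $h_nE\subseteq E$. Set
\[
\overline N=\gr N\Big/\sum_{i}\sum_{n<0}\bar a^i_n\gr N.
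\]
On $\overline N$ we have $\bar h(z)=0$ for $h\in\fa$, and $\bar a^i(z)=\sum_{0\leq n<m}\bar a^i_nz^{-n-1}$.

Since $R_U/\fa R_U$ is graded and finite dimensional, there is an $r$ such that $(a^i)^r\in\fa R_U$ for all $i$. By \eqref{eq:hom}, $\bar a^i(z)^r=0$ on $\overline N$. Thus $\overline N$ is generated from $E$ over the free supercommutative algebra on the $sm$ variables $\bar a^i_n$, $0\leq n<m$, modulo the coefficients of the $\bar a^i(z)^r$. All the variables are nilpotent in this quotient algebra, so it has some finite dimension $c(m)$.

Hence $\dim\overline N\leq c(m)\dim E$. Induction on filtration degree shows that $N$ is spanned by products of the negative modes $a^i_n$ applied to a subspace of dimension at most $c(m)\dim E$. This gives both the bound on $d(N)$ and the grading restrictions.
\end{proof}

In particular, every finitely-generated grading-restricted module lies in $\cC^1_U$. If such a module is simple, we can take $E$ to be spanned by a joint eigenvector for $\fa$ of lowest conformal weight. So there is a constant $c$, depending only on $U$, such that
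\begin{equation}\label{eq:uniform}
d(N)\leq c\quad\text{for every simple grading-restricted module }N.
\end{equation}

\subsection{Growth and finite length}

For the rest of this section $U$ is a simple $\ZZ$-graded VOA. For $N$ in $\cC^1_U$ set $p_N(t)=\sum_{\re\Delta\leq t}\dim N_{[\Delta]}$. The last inequality in the next lemma is Nahm's \cite{Na,Mi}; see \cite{GK} for level-by-level versions of his argument.

\begin{lem}\label{lem:growth}
Let $N,N_1,N_2,N_3$ lie in $\cC^1_U$, and let $\cY$ be a surjective intertwining operator of type $\binom{N_3}{N_1\,N_2}$. There is a constant $b$ such that, for all $t$,
\[
p_N(t)\leq d(N)\,p_U(t+b),\qquad p_{N_3}(t)\leq d(N_1)\,p_{N_2}(t+b).
\]
Moreover, $d(N_3)\leq d(N_1)d(N_2)$.
\end{lem}

\begin{proof}
Let $E$ be a graded complement to $C_1(N)$, and filter $N$ with each homogeneous $e\in E$ in degree $\re\wt e$. By induction on the weight, $N_{[\Delta]}\subseteq G_{\re\Delta}N$. For $n\geq0$, the weight of $v_ne$ has real part less than $\wt v+\re\wt e$. Therefore
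\begin{equation}\label{eq:regular}
\bar v_n=0\quad\text{on }\gr N\text{ for all }n\geq0.
\end{equation}

Let $v=v^1_{n_1}\cdots v^k_{n_k}\vac$ with all $n_j<0$. Then $Y(v,z)$ is a normally ordered product of divided derivatives of the $Y(v^j,z)$. It raises filtration degree by at most $\sum_j\wt v^j$, and in that degree it induces the product of the corresponding divided derivatives of the $\bar v^j(z)$. By \eqref{eq:regular} these are power series, and the constant term of their product is $\bar v^1_{n_1}\cdots\bar v^k_{n_k}$. It follows by induction on filtration degree that the map $U\otimes E\to N$, $v\otimes e\mapsto v_{-1}e$, is surjective. This proves the first inequality.

Now filter $N_1$ and $N_2$ in the same way, using subspaces $E_1$ and $E_2$. Let $Z$ be the quotient of $N_3$ either by $\bigoplus_{\re\Delta>t}(N_3)_{[\Delta]}$ or by $C_1(N_3)$. In both cases $Z$ is finite dimensional, and $L(0)$ and the negative modes act on it. Let $\Psi(w_1\otimes w_2)$ be the projection of $\cY(w_1,1)w_2$ to $Z$. The image of $\Psi$ is stable under $L(0)$, so the $L(0)$-conjugation formula and the surjectivity of $\cY$ show that $\Psi$ is surjective. For a negative mode $v_n$, the Jacobi identity gives
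\begin{align*}
v_n\Psi(w_1\otimes w_2)&=\Psi(w_1\otimes v_nw_2)+\sum_{j\geq0}\binom nj\Psi(v_jw_1\otimes w_2),\\
\Psi(v_nw_1\otimes w_2)&=\sum_{j\geq0}\binom nj\Big((-1)^jv_{n-j}\Psi(w_1\otimes w_2)-(-1)^{n-j}\Psi(w_1\otimes v_jw_2)\Big).
\end{align*}

Give $Z$ the image of the tensor product filtration. We obtain a surjection $\overline\Psi:\gr N_1\otimes\gr N_2\to\gr Z$. By \eqref{eq:regular}, the terms containing $v_j$ with $j\geq0$ disappear from both formulas in $\gr Z$. The first formula then says that $\overline\Psi$ commutes with the negative modes acting on the second factor. The second lets us move negative modes off the first factor. So $\overline\Psi$ is already surjective on $E_1\otimes\gr N_2$.

If $Z=N_3/C_1(N_3)$, the negative modes act as zero on $Z$. Then $E_1\otimes E_2$ surjects onto $\gr Z$, which gives the last inequality. In the other case, there is a constant $b'$, independent of $t$, such that any product of negative modes raising weights by more than $t+b'$ kills $Z$. For a suitable $b$, every homogeneous vector in $\gr N_2$ whose weight has real part greater than $t+b$ is a sum of such products applied to $E_2$. Hence $\dim Z\leq d(N_1)\,p_{N_2}(t+b)$.
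\end{proof}

\begin{thm}\label{thm:length}
With $c$ as in \eqref{eq:uniform}, every $N$ in $\cC^1_U$ satisfies
\[
\len N\leq c\,d(N).
\]
Consequently, $\cC^1_U$ is the category of finite-length grading-restricted generalized $U$-modules, and it is closed under submodules and contragredients.
\end{thm}

\begin{proof}
Take a chain of $k$ strict inclusions of submodules of $N$, and choose a simple subquotient $S_j$ of each successive quotient. The modules $S_j$, $S_j'$ and $U'$ are simple and grading restricted, so they lie in $\cC^1_U$, and $d(S_j)\leq c$. Skew-symmetry and adjunction turn the vertex operator of $S_j$ into a non-zero intertwining operator of type $\binom{U'}{S_j\,S_j'}$. It is surjective because $U'$ is simple.

Contragredients have the same graded dimensions, so Lemma \ref{lem:growth} gives a constant $b\geq 0$ such that
\[
k\,p_U(t-b)\leq c\sum_{j=1}^kp_{S_j}(t)\leq c\,p_N(t)\leq c\,d(N)\,p_U(t+b)
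\]
for all $t$. Since $U$ is strongly generated by $s$ vectors, $p_U(t)$ is at most the number of $s$-coloured partitions of size at most $t$. This grows subexponentially, so
\[
\liminf_{t\to\infty}\frac{p_U(t+b)}{p_U(t-b)}=1.
\]
Therefore $k\leq c\,d(N)$. Conversely, a finite-length grading-restricted module is finitely generated, so it lies in $\cC^1_U$ by Lemma \ref{lem:cof}.
\end{proof}

\subsection{Rigidity}

To handle half-integer gradings later, we allow $U$ to be self-contragredient only up to spectral flow.

\begin{thm}\label{thm:Urigid}
Suppose $U'\cong\sigma^\xi U$ for some $\xi\in\fa$ whose zero mode has integer eigenvalues on $U$. Then $\cC^1_U$ is a rigid braided tensor category.
\end{thm}

\begin{proof}
Theorems \ref{thm:length} and \ref{thm:HLZ} make $\cC^1_U$ an abelian braided monoidal category with a twist and a simple unit. Spectral flow preserves finite generation and the local finiteness of $L(0)$ and $\fa[t]$. So $\sigma^\xi$ is an autoequivalence of $\cC^1_U$, by Lemma \ref{lem:cof}. The symmetries of intertwining operators give
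\[
\Hom(X\tens Y,U)\cong\Hom(X\tens\sigma^\xi Y,U')\cong\Hom(X,(\sigma^\xi Y)'),
\]
so we may take $DY=(\sigma^\xi Y)'$ in Theorem \ref{thm:McR}. Finally, Theorem \ref{thm:length} and Lemma \ref{lem:growth} give
\[
\dim\End(X^{\tens n})\leq(\len X^{\tens n})^2\leq c^2d(X)^{2n},
\]
which is less than $n!$ for large $n$.
\end{proof}

\section{Results for general weight-lisse algebras}

\subsection{Twisting by a lattice}\label{sec:twist}

Let $V$ be weight-lisse for $\fh$. Choose any positive definite integral form $K$ on $Q$, and let $V_\Lambda=\bigoplus_{\alpha\in Q}V_\Lambda^\alpha$ be the vertex operator superalgebra of the lattice $\Lambda=(Q,K)$. Write $\fl=\CC\otimes_\ZZ Q$ for its Heisenberg fields. Set
\[
A=V\otimes V_\Lambda=\bigoplus_{\beta\in Q}A^\beta,\qquad A^\beta=\bigoplus_{\alpha\in Q}V^{\alpha+\beta}\otimes V_\Lambda^\alpha,\qquad U=A^0,\qquad\fa=\fh\oplus\fl.
\]

\begin{prop}\label{prop:twist}
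The algebra $U$ is lisse over $\fa$.
\end{prop}

\begin{proof}
By the graded Nakayama lemma, it suffices to show that $R_U/\fa R_U$ is finite dimensional. The images of all negative modes of $\fl$ vanish in this quotient. So the linear map
\[
q:V\longrightarrow R_U/\fa R_U,\qquad q(v)=v\otimes e^\alpha\quad(v\in V^\alpha),
\]
is surjective. For $v\in V^\alpha$ and $w\in V^{\gamma-\alpha}$, modulo the images of the negative modes of $\fl$ we have
\[
Y(v\otimes e^\alpha,z)(w\otimes e^{\gamma-\alpha})\equiv\pm z^{K(\alpha,\gamma-\alpha)}\,Y(v,z)w\otimes e^\gamma.
\]
The coefficients of positive powers of $z$ on the left lie in $C_2(U)$. Hence
\begin{equation}\label{eq:killed}
q(v_mw)=0\quad\text{whenever}\quad m\leq K(\alpha,\gamma)-K(\alpha,\alpha)-2.
\end{equation}
Also $q(h_{-1}w)=0$ for $h\in\fh$.

Filter $V$ with $\vac$ in degree $0$. Choose homogeneous generators $v^1,\dots,v^r$ of $R_V$ of positive weight, with charges $\alpha_1,\dots,\alpha_r$. Then $\gr V$ is a supercommutative algebra generated by the $\bar v^i_m$ with $m<0$. For $\gamma\in Q$, let $D_\gamma$ be its quotient by the following elements:
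\begin{itemize}
\item $\bar h_{-1}$ for $h\in\fh$;
\item $\bar v_m$ for all $\alpha\in Q$, all homogeneous $v\in V^\alpha$, and all $m$ as in \eqref{eq:killed}.
\end{itemize}
Then $\dim q(V^\gamma)$ is at most the dimension of the charge-$\gamma$ part $(D_\gamma)^\gamma$. We show that this part is always finite dimensional, and that it is zero for almost all $\gamma$.

Only finitely many of the $\bar v^i_m$ are non-zero in $D_\gamma$. By Gordan's lemma, the monomials of charge $\gamma$ in these variables form finitely many translates of the finitely generated monoid of monomials of charge $0$. For the first claim, it is therefore enough to show that each non-constant monomial
\[
\bar v^{i_1}_{m_1}\cdots\bar v^{i_k}_{m_k}\quad\text{with}\quad\alpha_{i_1}+\dots+\alpha_{i_k}=0
\]
is nilpotent in $D_\gamma$. If it is not, the Nullstellensatz gives an algebra homomorphism $\chi:D_\gamma\to\CC$ that does not kill it. By \eqref{eq:hom}, $\rho(v)=\chi(\bar v(z))$ defines a homomorphism $\rho:R_V\to\CC[[z]]$. Each $\rho(v^{i_j})$ is non-zero, so $\rho(v^{i_1}\cdots v^{i_k})$ is not nilpotent. On the other hand, $\rho(\fh)=0$, because all $\bar h_m$ vanish in $D_\gamma$. As $V$ is weight-lisse, $v^{i_1}\cdots v^{i_k}\in R_V^0$ is nilpotent modulo $\fh$. This is a contradiction.

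For the second claim, let $|\cdot|$ be the norm given by $K$, and consider a monomial of charge $\gamma\neq0$. By Carath\'eodory's theorem, $\gamma=\sum_ic_i\alpha_i$ with $c_i\geq0$, where the sum runs over a linearly independent set of charges occurring in the monomial. There are only finitely many such sets, so $\sum_ic_i\leq C|\gamma|$ for a constant $C$ independent of $\gamma$. From $|\gamma|^2=\sum_ic_iK(\alpha_i,\gamma)$ we see that the monomial contains a variable $\bar v^i_m$ with $K(\alpha_i,\gamma)\geq|\gamma|/C$. Once $|\gamma|/C\geq1+\max_iK(\alpha_i,\alpha_i)$, this variable is zero in $D_\gamma$, since $m\leq-1$. Thus $(D_\gamma)^\gamma=0$ for all but finitely many $\gamma$.
\end{proof}

Assume from now on that $V$ is simple. Then $A$ and $U$ are simple, and each $A^\beta$ is a simple $U$-module. For $h\in\fh$, define $\varphi(h)\in\fl$ by $K(\varphi(h),\alpha)=\alpha(h)$ for $\alpha\in Q$. The zero modes of the vectors $h-\varphi(h)$ commute with $U$. We call their joint generalized eigenvalues \emph{degrees}; thus $A^\beta$ has degree $\beta$. For a weight $V$-module $M$, the degree-$\mu$ part of $X=M\otimes V_\Lambda$ is
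\[
X^\mu=\bigoplus_{\alpha\in Q}M^{\mu+\alpha}\otimes V_\Lambda^\alpha.
\]

\begin{lem}\label{lem:degree}
Let $M$ be an object of $\cW_V$ with charges in $\mu+Q$, and let $X=M\otimes V_\Lambda$. Then $X^\mu$ lies in $\cC^1_U$, and $\len_VM\leq\len_UX^\mu$.
\end{lem}

\begin{proof}
Since $A^\beta\cdot A^{-\beta}=U$, every $A$-submodule $Z\subseteq X$ satisfies
\begin{equation}\label{eq:strong}
Z^{\mu+\beta}=(A^\beta\cdot A^{-\beta})\cdot Z^{\mu+\beta}\subseteq A^\beta\cdot Z^\mu.
\end{equation}
So $Z$ is determined by $Z^\mu$, which proves the inequality of lengths. In particular, the finitely-generated $A$-module $X$ is generated by finitely many vectors $x_i\in X^\mu$. It is then spanned by the vectors $a_nx_i$, so the $x_i$ generate $X^\mu$ over $U$. As $\fa[t]$ acts locally finitely on $X$, Proposition \ref{prop:twist} and Lemma \ref{lem:cof} apply.
\end{proof}

\subsection{The tensor category of weight modules}

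\begin{thm}\label{thm:main}
Let $V$ be a simple self-contragredient vertex operator superalgebra of CFT type that is weight-lisse for $\fh$. Assume that $V^0$ is purely even and $\ZZ$-graded. Then:
\begin{enumerate}
\item Every object of $\cW_V$ has finite length. The categories $\cW_V$ and $\cO_V$ are closed under subquotients and contragredients.
\item $\cW_V$ admits the vertex algebraic braided tensor (super)category structure of \cite{HLZ}, and $\cO_V$ is a tensor subcategory.
\item Both categories are rigid, with duals given by contragredients. If $V$ is $\ZZ$-graded, both are ribbon with twist $e^{2\pi iL(0)}$.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1: the choice of lattice.} Each $V^\alpha$ is a simple $V^0$-module. So it has a single parity $p(\alpha)\in\ZZ/2\ZZ$, and its weights lie in a single coset $s(\alpha)\in\frac12\ZZ/\ZZ$. Both $p$ and $s$ are homomorphisms on $Q$.

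Fix a basis $\{\varepsilon_i\}$ of $Q$. Let $K$ be diagonal in this basis, with $K(\varepsilon_i,\varepsilon_i)\in\{2,3\}$ of parity $p(\varepsilon_i)$. Define $y\in\fl$ by
\[
K(y,\varepsilon_i)\in\{0,\tfrac12\},\qquad K(y,\varepsilon_i)\equiv s(\varepsilon_i)+\tfrac12p(\varepsilon_i)\pmod\ZZ.
\]
Add $y_{-2}\vac$ to the standard conformal vector of $V_\Lambda$. Then $e^\alpha$ has weight $\frac12K(\alpha,\alpha)-K(y,\alpha)$, which is positive for $\alpha\neq0$. With these choices $A$ is of CFT type, and $U$ is a simple, purely even, $\ZZ$-graded VOA. It is lisse over $\fa$ by Proposition \ref{prop:twist}, since this property does not depend on the conformal vector.

Let $f\in U'$ be the functional dual to $\vac$. The new operator $L(1)$ is the standard one minus $2y_1$. The standard one kills $V^0_{(1)}\oplus\fl$, because $V$ is self-contragredient. Charged vectors in $U_{(1)}$ are killed by both $L(1)$ and $y_1$. So for $u\in U_{(1)}$,
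\[
(L(-1)f)(u)=f(L(1)u)=-2f(y_1u)=2(y_{-1}f)(u).
\]
The zero mode of $2y$ has integer eigenvalues on $U$, and this identity says that $L(-1)$ kills $f$ in $\sigma^{-2y}U'$. Thus $f$ is a vacuum-like vector and gives a non-zero homomorphism $U\to\sigma^{-2y}U'$ \cite{Li1}. By simplicity, $U'\cong\sigma^{2y}U$.

Theorem \ref{thm:Urigid} now shows that $\cC=\cC^1_U$ is rigid. Lemma \ref{lem:degree} and Theorem \ref{thm:length} show that objects of $\cW_V$ have finite length, and the rest of (1) follows.

\smallskip
\emph{Step 2: weight modules as induced modules.} Each $A^\beta$ lies in $\cC$, so Theorem \ref{thm:ext} applies to $A$. Call a module \emph{integral} if the zero modes of $\fl$ act semisimply with eigenvalues in $\Lambda$. Let $\cD$ be the full subcategory of $\rep^0A$ whose objects are integral and isomorphic to $\cF(N)$ for some $N$ in $\cC$. We claim that $M\mapsto M\otimes V_\Lambda$ is an equivalence $\cW_V\to\cD$. It is clearly fully faithful.

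Let $M$ lie in $\cW_V$. After splitting it into summands, we may assume its charges lie in one coset $\mu+Q$. By Lemma \ref{lem:degree}, $X=M\otimes V_\Lambda$ lies in $\rep^0A$. The action of $A$ gives a degree-preserving morphism $\cF(X^\mu)\to X$ that is bijective in degree $\mu$. The argument for \eqref{eq:strong} uses only associativity of the action and surjectivity of $A^\beta\tens A^{-\beta}\to U$. So it applies in $\rep A$ to the kernel and cokernel of this morphism, and both are zero. Thus $X$ lies in $\cD$.

Conversely, let $X=\cF(N)$ lie in $\cD$. We may assume that $N$ has a single degree $\mu$. Modules for $V_\Lambda$ are completely reducible and the simple ones are indexed by $\Lambda^*/\Lambda$ \cite{DLM,DL}. Integrality therefore gives $X\cong M\otimes V_\Lambda$, where $M$ is the generalized $V$-module of vectors killed by all $u_n$ with $u\in V_\Lambda$ and $n\geq0$. The module $M$ is finitely generated because $X$ is. For $\beta\in Q$, the space $M^{\mu+\beta}\otimes\vac$ lies in the degree-$(\mu+\beta)$ part $A^\beta\tens N$ of $X$, which is grading restricted. Hence $M$ lies in $\cW_V$.

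\smallskip
\emph{Step 3: $\cD$ is a rigid tensor subcategory of $\rep^0A$.} It contains $A$. It is closed under tensor products, because $\cF$ is monoidal and zero modes of weight-one vectors act as derivations on intertwining operators.

Let $\cF(N)$ lie in $\cD$. Its dual in $\rep A$ is $\cF(N^*)$. The monodromy of $N$ with each $A^\beta$ is trivial. In a rigid braided category this property passes to $N^*$, so $\cF(N^*)$ is local. For $\eta\in\Lambda^*$, the operator $e^{2\pi i\eta_0}$ is a monoidal natural automorphism of the identity functor of $\cC$, and an object is integral exactly when all these operators are trivial on it. They are trivial on $N$, and hence on $N^*$. So $\cF(N^*)$ is integral and lies in $\cD$.

\smallskip
\emph{Step 4: the tensor structure is the vertex algebraic one.} Let $M_1,M_2,M_3$ lie in $\cW_V$. The map $\cY\mapsto\cY\otimes Y_{V_\Lambda}$ is a bijection from $V$-intertwining operators among the $M_i$ to $A$-intertwining operators among the $M_i\otimes V_\Lambda$. Its inverse is restriction to $M_1\otimes\vac$ and $M_2\otimes\vac$. Indeed, the commutator formula shows that the restriction takes values in $M_3\otimes\vac$, and an intertwining operator is determined by its values on generators.

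Thus the tensor product transported from $\cD$ has the universal property of the vertex algebraic tensor product in $\cW_V$. The unit, braiding and associativity isomorphisms of $\rep^0A$ are characterized by identities among the tensor product intertwining operators and their convergent products and iterates. Evaluating these identities on vectors $m\otimes\vac$ gives the ones that define the structure of \cite{HLZ} on $\cW_V$. The derivation property of zero modes shows that $\cO_V$ is closed under tensor products. This proves (2), and Step 3 gives rigidity of $\cW_V$.

Since $V\cong V'$, duals are contragredients, as explained in \cite[Section 2.1]{CMY}. So $\cO_V$ is also rigid. If $V$ is $\ZZ$-graded, then $e^{2\pi iL(0)}$ is a twist that commutes with taking contragredients, so it is a ribbon structure.
\end{proof}

\section{Rigid tensor categories for \texorpdfstring{$W$}{W}-(super)algebras}

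\subsection{The algebras}

We give each $W$-algebra the conformal vector of the Dynkin grading, and take $\fh$ to be a Cartan subalgebra of its weight-one Lie algebra. We write $X_V$ for the reduced spectrum of $R_V$.

\begin{thm}\label{thm:examples}
The hypotheses and conclusions of Theorem \ref{thm:main} hold for the following simple algebras, where $n\geq2$ and $u,v$ are coprime:
\begin{enumerate}
\item $W_k(\fsl_n,\sub)$ for $k=-n+u/v$ with $u\geq n$ and $v\geq n-1$.
\item $W_k(\mathfrak{so}_{2n+1},\sub)$ for every admissible $k$ such that $\sub\in X_{L_k(\mathfrak{so}_{2n+1})}$.
\item The principal $W$-superalgebra $W_\ell(\fsl_{n|1})$ for $\ell=-(n-1)+v/u$ with $u,v\geq n$.
\item $L_k(\fsl_3)$ and $L_k(\mathfrak{sp}_{2n})$ for every admissible $k$ with denominator $2$.
\end{enumerate}
\end{thm}

\begin{proof}
In cases (1) and (2), $\fh=\CC h$. The algebra $V$ is strongly generated by charge-zero fields of integer weight and two fields $G^\pm$ of charge $\pm1$. The latter have weight $n/2$ in type $A$ and weight $n$ in type $B$. So $V^0$ is $\ZZ$-graded. Weight-one fields are primary for the Dynkin grading \cite{KW}, so $V$ is self-contragredient.

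We use the following results of Arakawa \cite{Ar1}. For admissible $k$, the variety $X_{L_k(\fg)}$ is an orbit closure in the nilpotent cone $\cN$. For $\fg=\fsl_n$ it is $\{x:x^v=0\}$. The reduction $H_f(L_k(\fg))$ has associated variety $X_{L_k(\fg)}\cap\cS_f$, where $\cS_f$ is the Slodowy slice, and it is non-zero when $f\in X_{L_k(\fg)}$. In our cases $V$ is a quotient of this reduction, so $X_V$ is contained in $Y=\cN\cap\cS_{\sub}$.

The variety $Y$ is an irreducible Poisson surface \cite{Sl}, and $h$ is the Hamiltonian of the torus action. The element $\sub$ is regular in the Levi subalgebra centralizing this torus, so $\sub$ is the only fixed point in $Y$. In particular the action is non-trivial. Therefore $h\neq0$ on $Y$, and the graded domain $\CC[Y]^0$ has dimension at most one. Hence $\CC[Y]^0/(h)$ is finite dimensional, and $V$ is weight-lisse.

For (3), take $V$ as in (1) and $K=1$ in Section \ref{sec:twist}. The field $h-\varphi(h)$ has level $(n-1)(k+n)/n\neq0$. It generates a Heisenberg algebra $H$, whose commutant in $V\otimes V_\ZZ$ is $S=W_\ell(\fsl_{n|1})$ by \cite[Theorem 4.4]{CGN}. Thus $U=S\otimes H$. By Proposition \ref{prop:twist}, $R_S\otimes R_H$ is finite over $S(\fa)$. Setting the generator of $H$ to zero shows that $S$ is lisse over its own Heisenberg field. Its charge-zero part lies in $V^0\otimes V_\ZZ^0$, which is even and $\ZZ$-graded, and $L(1)S_{(1)}=0$.

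In case (4), $X_V$ is the closure of the minimal nilpotent orbit \cite{Ar1}. For $\fsl_3$ it consists of traceless matrices $(x_iy_j)$, and for $\mathfrak{sp}_{2n}$ it is $\CC^{2n}/\{\pm1\}$ with Darboux coordinates $x_i,y_i$. In both cases every charge-zero function is a polynomial in the $x_iy_i$, and these functions come from $\fh$.
\end{proof}

\subsection{Simple, projective, and \texorpdfstring{$C_1$}{C1}-cofinite modules}

Let $V=W_k(\fsl_n,\sub)$ with $k=-n+u/v$ and $u,v\geq n$. The operator $D_0=L(0)-(\frac n2-1)h_0$ gives $G^+$ weight $1$ and $G^-$ weight $n-1$. It is the conformal weight operator for an even good grading. For $\ell\in\ZZ$, put $D_\ell=D_0+\ell h_0$. Call a module \emph{$\ell$-bounded} if the real parts of its $D_\ell$-eigenvalues are bounded below. Equivalently, its spectral flow by $\ell h$ is lower bounded for $D_0$.

We use two known facts. First, the Zhu algebra for $D_0$ has only finitely many central characters \cite[Theorem 8.1]{Ar2}, \cite[Sections 3--4]{AvE}. So the lowest $D_\ell$-eigenvalues of all simple $\ell$-bounded modules lie in a finite set $\Sigma_\ell$. Second, Fehily's embedding of $V$ into the principal $W$-algebra tensored with a half-lattice algebra \cite{Fe} yields non-zero objects of $\cO_V$ with charges in any given coset $\lambda+\ZZ$. The next theorem extends to all $n$ two properties established for $n=2$ in \cite{ACK}.

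\begin{thm}\label{thm:proj}
Every simple weight $V$-module is $\ell$-bounded for some $\ell\in\ZZ$. The category $\cO_V$ has enough projectives.
\end{thm}

\begin{proof}
Let $M$ be simple with charges in $\lambda+\ZZ$, and write its charges as $\lambda+j$. Apply Lemma \ref{lem:degree} with $K=1$ and $\mu=\lambda+\beta$. It shows that $\re L(0)+\frac12j^2-\beta j$ is bounded below on $M$ for every $\beta\in\ZZ$, and hence by convexity for every real $\beta$. So $\re D_0+\frac12j^2$ is bounded below. Its values lie in a coset of $\frac12\ZZ$, so it attains its minimum at a homogeneous vector $w$, of charge $\lambda+\ell$ say.

A mode of $G^\pm$ of $D_0$-degree $\delta\in\ZZ$, applied to $w$, changes this function by $\delta\pm\ell+\frac12$. It therefore kills $w$ whenever its $D_\ell$-degree $\delta\pm\ell$ is negative. Modes of negative degree of the charge-zero generators also kill $w$. Filter $M$ using $E=\CC w$. Then $\gr M$ is generated from $w$ by modes of non-negative $D_\ell$-degree, so $M$ is $\ell$-bounded.

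The category $\cO_V$ is the direct sum of its subcategories $\cB(\lambda,\Delta)$ of modules with charges in $\lambda+\ZZ$ and $D_0$-eigenvalues in $\Delta+\ZZ$. If $\cB(\lambda,\Delta)$ contains an $\ell$-bounded simple module, then $\Delta+\ell\lambda\in\Sigma_\ell+\ZZ$. For $\lambda$ outside a countable set, this condition determines $\ell$. Fix such a $\lambda$, and fix $\Delta$ with $\cB=\cB(\lambda,\Delta)\neq0$. Then the real parts of the $D_\ell$-eigenvalues on all objects of $\cB$ have a common lower bound.

Choose a simple object $S$ of $\cB$ and a non-zero space $S^\mu_{[\Delta']}$. Any object $M$ of $\cO_V$ with simple top $S$ lies in $\cB$ and is generated by a vector $w\in M^\mu_{[\Delta']}$. Take $U$ as in the proof of Theorem \ref{thm:main}. Then $w\otimes\vac$ generates $X^\mu$ over $U$. Let $E$ be the $\fa[t]$-module generated by $w\otimes\vac$. The common lower bound and the semisimplicity of $h_0$ bound $\dim E$ independently of $M$. Each generator of $R_U$ is a finite sum of tensors in $V\otimes V_\Lambda$, and the fields of $V_\Lambda$ are regular on $\vac$. So the integer $m$ in Lemma \ref{lem:cof} can also be chosen independently of $M$. By that lemma, Theorem \ref{thm:length} and Lemma \ref{lem:degree}, the length of $M$ is bounded independently of $M$.

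Let $P$ have maximal length among objects with simple top $S$. A non-split extension of $P$ by a simple submodule would be a longer object with simple top $S$. So no such extension exists, and $P$ is projective. By rigidity, $P\tens P'\tens M$ is projective for every $M$ in $\cO_V$, and it surjects onto $M$.
\end{proof}

\begin{prop}\label{prop:C1}
For $V$ as in Theorem \ref{thm:examples}(1) or (2), the category $\cC^1_V$ is closed under submodules and contragredients. It is a rigid tensor subcategory of $\cW_V$.
\end{prop}

\begin{proof}
Let $g$ be the weight of $G^\pm$. Clearly $\cC^1_V\subseteq\cW_V$. We claim that an object $M$ of $\cW_V$ lies in $\cC^1_V$ if and only if there is a constant $b$ such that
\begin{equation}\label{eq:cone}
\re\Delta\geq g\,|\re\mu|-b\qquad\text{whenever }M^\mu_{[\Delta]}\neq0.
\end{equation}
If $M$ lies in $\cC^1_V$, it is spanned by products of negative modes of the generators applied to a finite-dimensional space. This gives \eqref{eq:cone}.

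Conversely, assume \eqref{eq:cone}, and filter $M$ using a finite-dimensional generating space that is stable under $L(0)$ and $\fh[t]$. For $m\geq0$, the operator $(\bar G^\pm_m)^j$ changes charge by $\pm j$ and weight by $j(g-m-1)$. By \eqref{eq:cone}, it vanishes for large $j$. The remaining generators have charge zero and are nilpotent modulo $h$ in $R_V$. The proof of Lemma \ref{lem:cof} now shows that $M$ lies in $\cC^1_V$.

Condition \eqref{eq:cone} passes to submodules and contragredients. Tensor products of $C_1$-cofinite modules are $C_1$-cofinite \cite{Mi}, \cite[Corollary 2.12]{CMY3}, so Theorem \ref{thm:main} gives the last assertion.
\end{proof}

\section{Affine \texorpdfstring{$\fsl_3$}{sl(3)} at admissible levels}\label{sec:sl3}

It was shown in \cite{CMY} that grading-restricted modules for a quasi-lisse algebra need not close under tensor products. We now find a similar failure for weight modules, even with $\fh$ a full Cartan subalgebra.

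\begin{thm}\label{thm:sl3}
Let $V=L_k(\fsl_3)$, where $k=-3+u/v$ with $u\geq3$ and $u,v$ coprime. If $v\leq2$, then $V$ is weight-lisse, and $\cO_V$ and $\cW_V$ are ribbon categories. If $v\geq3$, then neither category admits the tensor category structure of \cite{HLZ}, and $V$ is not weight-lisse.
\end{thm}

For $v=1$ the algebra is lisse, and $v=2$ is part of Theorem \ref{thm:examples}. So assume $v\geq3$.

Let $W=W_k(\fsl_3,\sub)$, with generators $J$, $G^\pm$ and a Virasoro field. Let $S$ be the $\beta\gamma$ algebra. Let $\Pi$ be the half-lattice algebra generated by $c,d,e^{\pm c}$, where $\langle c,c\rangle=\langle d,d\rangle=0$ and $\langle c,d\rangle=2$. By \cite{ACG}, there is a conformal embedding of $V$ into $B=W\otimes S\otimes\Pi$ such that
\begin{gather*}
e_1=-\gamma e^c,\qquad e_2=\beta,\qquad e_3=e^c,\qquad f_1=G^++\cdots,\qquad f_2=G^-e^{-c}+\cdots,\\
h_1=-2J+{:}\gamma\beta{:}-\tfrac{2k+9}{6}c+\tfrac12d,\qquad h_2=J-2\,{:}\gamma\beta{:}+\tfrac{4k+9}{6}c+\tfrac12d.
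\end{gather*}
The omitted terms lie in the subalgebra generated by $J$, $S$ and $\Pi$. These formulas show that $V$ and $e^{-c}$ generate $B$: one obtains in turn $\beta$, $\gamma$, $c$, $J$, $d$ and $G^\pm$, and then the Virasoro field of $W$ from the operator product of $G^+$ and $G^-$. With $\alpha_1,\alpha_2$ the simple roots and $\theta=\alpha_1+\alpha_2$, the charged generators have the following charges and Sugawara weights:
\[
\begin{array}{c|ccccc}
&\beta&\gamma&e^{\pm c}&G^+&G^-\\\hline
\text{charge}&\alpha_2&-\alpha_2&\pm\theta&-\alpha_1&\alpha_1\\
\text{weight}&1&0&\pm1&1&2
\end{array}
\]

By bosonization \cite{FMS}, $S$ is the degree-zero part of a simple vertex superalgebra $\bigoplus_{a\in\ZZ}S_a$, namely the symplectic fermions tensored with $V_{\sqrt{-1}\ZZ}$. Here $S_a$ is the Fock module for $S$ generated by a vector $s_a$ with $\beta_ns_a=0$ for $n\geq a$ and $\gamma_ns_a=0$ for $n\geq-a$. Set $B^a=W\otimes S_a\otimes\Pi$. Then $\bigoplus_aB^a$ is a simple vertex superalgebra, and its vertex operator $Y$ restricts to surjective $V$-intertwining operators of type $\binom{B^{a+b}}{B^a\,B^b}$.

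\begin{lem}\label{lem:Ba}
The $V$-modules $B^{-1}$, $B^0$ and $B^1$ lie in $\cO_V$. The module $B^2$ has an infinite-dimensional space of fixed charge and conformal weight.
\end{lem}

\begin{proof}
Let $|a|\leq1$, and put $w_j=\vac\otimes s_a\otimes e^{jc}$ for $j\in\ZZ$. The module $B^a$ is spanned by monomials applied to the $w_j$. The operators in these monomials are the $\beta_n$ with $n<a$, the $\gamma_n$ with $n<-a$, and the negative modes of $c$, $d$ and the generators of $W$.

Choose $x\in\fh$ with $\theta(x)=-1$ and $\alpha_2(x)=a-\frac12$, and let $D=L(0)+x_0$. All $w_j$ have the same $D$-eigenvalue. The listed modes of $\beta$, $\gamma$, $G^+$ and $G^-$ raise $D$ by at least $\frac12$, $\frac12$, $\frac32+a$ and $\frac32-a$, respectively, and the other listed modes raise it by at least $1$. So only finitely many monomials have $D$-degree below any given bound. Given the monomial, the charge determines $j$. Hence $B^a$ is a weight module, and each $w_j$ spans the space of its charge and conformal weight.

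Let $N$ be the $V$-submodule generated by all the $w_j$, and let $e=(e_3)_{-1}$. Then $ew_j=w_{j+1}$. The operator $e$ is invertible on $B^a$, since it is the shift $e^{jc}\mapsto e^{(j+1)c}$ plus terms that lower the number of modes of $d$. Since $\operatorname{ad}e$ is locally nilpotent on $U(\widehat{\fsl}_3)$, each $g\in U(\widehat{\fsl}_3)$ satisfies $ge^m\in e\,U(\widehat{\fsl}_3)$ for large $m$. Thus $gw_j=ge^mw_{j-m}\in eN$, and so $e^{-1}N=N$.

Write $Y(e^c,z)=P(z)+R(z)$, where $P(z)$ collects the non-negative powers of $z$. All these modes commute, $P(0)=e$, and $R(z)$ lowers the number of modes of $d$. Therefore
\[
Y(e^{-c},z)=\sum_{m\geq0}(-1)^mP(z)^{-m-1}R(z)^m,
\]
and the sum is finite on each vector. So the modes of $e^{-c}$ preserve $N$. It follows that $N$ is a $B$-submodule of the simple $B$-module $B^a$, whence $N=B^a$.

Next, $(f_3)_1w_j=\lambda_jw_{j-1}$ for some scalars $\lambda_j$. The relation $[e,(f_3)_1]=(h_1+h_2)_0-k$ shows that $\lambda_j-\lambda_{j+1}-2j$ is independent of $j$. So $\lambda_j$ is a quadratic polynomial in $j$, and it is non-zero for $j\ll0$. A single $w_j$ therefore generates $B^a$.

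Finally, $W=H_{\sub}(L_k(\fsl_3))$ by \cite{Ar3}. Since $v\geq3$, its associated variety is the whole surface $\cN\cap\cS_{\sub}$ \cite{Ar1}, which has equation $G^+G^-=J^3$ after rescaling. Thus $G^-$ is not nilpotent in $R_W$, and the vectors
\[
(G^-_{-1})^j\vac\otimes\beta_1^js_2\otimes e^{-jc}\in B^2,\qquad j\geq0,
\]
are linearly independent. By the table, they all have the same charge and conformal weight.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sl3}]
Suppose that $v\geq3$ and that $\cO_V$ or $\cW_V$ has the structure of \cite{HLZ}. Consider the product $Y(u_1,z_1)Y(u_2,z_2)u_3$ for $u_1,u_2\in B^1$ and $u_3\in B^{-1}$. By Lemma \ref{lem:Ba}, all modules involved lie in the category, including the intermediate module $B^0$. Associativity then provides a finitely-generated weight module $M$ and intertwining operators $\cY^1$ of type $\binom{B^1}{M\,B^{-1}}$ and $\cY^2$ of type $\binom{M}{B^1\,B^1}$ such that
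\begin{align*}
\langle w',\cY^1(\cY^2(u_1,z_0)u_2,z_2)u_3\rangle&=\langle w',Y(u_1,z_0+z_2)Y(u_2,z_2)u_3\rangle\\
&=\langle w',Y(Y(u_1,z_0)u_2,z_2)u_3\rangle
\end{align*}
for $w'\in(B^1)'$ and real $z_2>z_0>0$. The second equality is associativity in $\bigoplus_aB^a$.

Let $(u_1)^M_nu_2$ be the coefficient of $z_0^{-n-1}(\log z_0)^0$ in $\cY^2(u_1,z_0)u_2$. The powers of $z_0$ are bounded below and lie in finitely many cosets of $\ZZ$, so we may compare coefficients. This gives
\[
\cY^1\big((u_1)^M_nu_2,z_2\big)u_3=Y\big((u_1)_nu_2,z_2\big)u_3.
\]
In a simple vertex superalgebra, $Y(w,z)u_3=0$ forces $w=0$ when $u_3\neq0$. Hence every linear relation among the vectors $(u_1)^M_nu_2\in M$ also holds among the vectors $(u_1)_nu_2$, which span $B^2$. For homogeneous $u_1$ and $u_2$, corresponding vectors have the same charge and conformal weight. Therefore
\[
\dim(B^2)^\mu_{[\Delta]}\leq\dim M^\mu_{[\Delta]}<\infty
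\]
for all $\mu$ and $\Delta$, contradicting Lemma \ref{lem:Ba}. By Theorem \ref{thm:main}, $V$ cannot be weight-lisse.
\end{proof}

\end{document}
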